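\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem*{Main}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[Generators and null vectors of the space of KdV fields]{Generators and null vectors of the space of KdV fields and of affine hyperelliptic Jacobians}
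\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{KdV hierarchy, Local fields, Null vectors, Mumford system, Hyperelliptic abelian functions}

\begin{abstract}
We prove the conjecture of Babelon, Bernard and Smirnov that the local fields of the KdV hierarchy are generated, under the flows, by polynomials in the Gelfand--Dickey densities, and that their fermionic null vectors give all the relations. We prove the same for the descendants of every even power of the wave function. As an application, we prove the conjectures of Nakayashiki and Smirnov on the ring of functions and the cohomology of affine hyperelliptic Jacobians, in every genus and including all singular curves.
\end{abstract}


\maketitle
\tableofcontents

\section{Introduction}\label{intro}
The flows of an integrable hierarchy commute, so its local fields form a module over a polynomial ring. A minimal set of generators of this module lists the fields whose averages must be computed in a state invariant under all the flows. For the Korteweg--de Vries (KdV) hierarchy the module is the ring of differential polynomials $\cA=\C[u,u',u'',\dots]$. The ring $\D=\C[\p_1,\p_2,\dots]$ acts on it through the flows $\p_ku=S_k'$, where $S_1=u,\ S_2,\dots$ are the Gelfand--Dickey densities.

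In \cite{BBS}, Babelon, Bernard and Smirnov were led by the form factors of the restricted sine-Gordon model to the conjecture
\begin{equation}\label{conj}
\cA=\D\cdot\C[S],\qquad \C[S]=\C[S_1,S_2,\dots].
\end{equation}
They found two families of relations, the null vectors, and wrote them in terms of free fermions. They showed that the quotient of $\D\otimes\C[S]$ by these relations has the character of $\cA$, and their count also covers descendants of degenerate primary fields. Fermionic descriptions of local fields were later developed in \cite{BJMS,JMS}. The equality of characters does not prove \eqref{conj}, because further relations could compensate for missing fields. Nakayashiki \cite{N-KdV} constructed a free resolution of $\cA$ under a companion conjecture, namely that $\cA$ is generated by the minors of the matrix $(\p_k\p_l\log\tau)$.

In \cite{NS}, Nakayashiki and Smirnov posed the finite-dimensional version of the problem. Here $\cA$ is replaced by the ring $R_f$ of functions on the level set of the Mumford system with spectral curve $y^2=f(x)$, $\deg f=2g+1$. For a smooth curve this is the ring of abelian functions with poles on the theta divisor. Their conjectures describe the cohomology of $R_f$, for smooth curves and for $f=x^{2g+1}$, and predict a free resolution of $R_f$ over the invariant differential operators. The cohomology for smooth curves was computed by Nakayashiki \cite{N-theta}. The resolution was established for $g=2$ in \cite{CN} and for $g=3$ in \cite{N-3}. Inoue, Vanhaecke and Yamazaki \cite{IVY} obtained partial results on the cohomology for $f=x^{2g+1}$. As far as we know, \eqref{conj} has remained open, and so have the resolution and the singular case for $g\ge4$.

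We prove all of these conjectures. We work with the modules
\[
\cM_n=\bigoplus_{j=0}^n\cA\,\psi^{n-j}(\psi')^j\quad(n\ge0),\qquad
\cF_\alpha=\cA[\psi'/\psi]\,\psi^\alpha\quad(\alpha\in\C),
\]
where $\psi$ is the wave function at zero energy. Thus $\cM_0=\cA$, and the $\cM_n$ are classical limits of degenerate Virasoro modules. The argument has two parts.

\textbf{Step 1.} To show that a linear functional on $\cM_n$ vanishes if it kills $\C[S]\psi^n$ and all time derivatives.

\textbf{Step 2.} To derive the null vectors and to compare characters.

The second step follows \cite{BBS,NS}, and we give full proofs of what we need from it. The new ingredient is the first step. Its method resembles, and in its use of a monomial ordering follows, the proof by Liu, Wang and Zhang \cite[Sect.\,3.2]{LWZ} that the bihamiltonian structure of the Dubrovin--Zhang hierarchy \cite{DZ} is polynomial. They show that a generating series of Virasoro symmetries cannot annihilate a nonzero polar part. For this they isolate poles of the highest order, and they compute the diagonal coefficient of the series for an ordering of monomials by partitions. By the residue pairing, our functional is also a polar part, and it is annihilated by the generating series of the KdV flows. In suitable coordinates on the jet space both arguments can be applied to it, and each works where the other fails.

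\begin{Main}
\leavevmode
\begin{enumerate}
\item For every $n\ge0$ we have $\cM_n=\D\cdot\C[S]\psi^n$. In particular \eqref{conj} holds. For $\alpha\notin\Z$ the map $\D\otimes\C[S]\psi^\alpha\to\cF_\alpha$ is bijective.
\item The kernel of $\D\otimes\C[S]\psi^{2m}\to\cM_{2m}$ is the space of null vectors \eqref{null}. Up to a shift of weights, $\cM_{2m}$ is the $m$-th syzygy module of $\cA$ over $\D$, and
\begin{equation}\label{tor}
\ch\Tor_j^{\D}(\cM_{2m},\C)=q^{-m^2}\,\frac{q^{(m+j)^2}-q^{(m+j+2)^2}}{\prod_{k\ge1}(1-q^{2k})},\qquad j\ge0 .
\end{equation}
\end{enumerate}
\end{Main}

For the application to Jacobians, put $\D_g=\C[\p_1,\dots,\p_g]$ and let $\Omega_{kl}\in R_f$ be the Kleinian functions \eqref{Omega}. Let $H$ be the vector space with basis $dt_1,\dots,dt_g,\eta_1,\dots,\eta_g$, and put
\[
\omega=\sum_kdt_k\wedge\eta_k,\qquad P^k=\Lambda^kH/\,\omega\wedge\Lambda^{k-2}H .
\]
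We map $H$ to the $1$-forms over $R_f$ by $\eta_l\mapsto\sum_k\Omega_{kl}\,dt_k$.

\begin{Th}\label{NS}
Let $f$ be any monic polynomial of degree $2g+1$, $g\ge1$.
\begin{enumerate}
\item The $\D_g$-module $R_f$ is generated by the minors of $(\Omega_{kl})$, including the empty minor $1$. It has the free resolution
\[
0\to\D_g\otimes P^0\to\D_g\otimes P^1\to\dots\to\D_g\otimes P^g\to R_f\to0
\]
with differential $\sum_k\p_k\otimes dt_k\wedge$.
\item The natural map from $P^k$ to the $k$-th cohomology of $R_f\otimes\Lambda(dt_1,\dots,dt_g)$ is bijective for $0\le k\le g$. So this cohomology has dimension $\binom{2g}{k}-\binom{2g}{k-2}$.
\end{enumerate}
Moreover, $\cA$ is generated over $\D$ by the minors of $(\p_k\p_l\log\tau)_{k,l\ge1}$.
\end{Th}

Sect.\,\ref{prelim} fixes the notation for the KdV hierarchy, the fermions and the Mumford system. Both theorems are proved in Sect.\,\ref{proofs}. Sect.\,\ref{conc} draws a consequence for the quantum KdV hierarchy.

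\section{The KdV hierarchy and the Mumford system}\label{prelim}
Our spaces are graded by a \emph{weight}, and $\ch M=\sum_w\dim M_w\,q^w$. The weight of $u^{(k)}$ is $k+2$. The equation
\begin{equation}\label{res}
2SS''-(S')^2=4(z-2u)S^2-4z
\end{equation}
determines the coefficients of $S(z)=1+\sum_{k\ge1}S_kz^{-k}$ recursively. For example, $S_1=u$ and $S_2=\frac14u''+\frac32u^2$. The density $S_k$ has weight $2k$ and linear part $4^{1-k}u^{(2k-2)}$. Hence $\cA$ is the polynomial ring in the $S_k$ and $S_k'$.

The KdV flows are the commuting derivations $\p_k$ of weight $2k-1$ with $\p_1=\p_x$ and $\p_ku=S_k'$. They extend to commuting derivations of $\cA[\psi,\psi']$, where $\psi''=-2u\psi$. Their generating series $\cD(\la)=\sum_{k\ge1}\la^{-k}\p_k$ satisfies the standard identities (see \cite{Dickey})
\begin{equation}\label{flows}
\cD(\la)S(z)=\frac{S(\la)S'(z)-S'(\la)S(z)}{\la-z},\qquad
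\cD(\la)\psi=\frac{S(\la)\psi'-\frac12S'(\la)\psi}{\la}.
\end{equation}
This makes $\cM_n$ and $\cF_\alpha$ into $\D$-modules. We give $\psi$ the weight $0$ and $v=\psi'/\psi$ the weight $1$, so that
\begin{equation}\label{chM}
\ch\cF_\alpha=\frac1{\prod_{k\ge1}(1-q^k)},\qquad \ch\cM_n=\frac{1-q^{n+1}}{\prod_{k\ge1}(1-q^k)}.
\end{equation}

Let $e_k$, $k\in\Z$, be anticommuting symbols. For $j\in\Z$ let $\Lambda_j$ be the space with basis
\[
e_{j,\kappa}=e_{j+1-\kappa_1}\wedge e_{j+2-\kappa_2}\wedge\cdots,
\]
where $\kappa$ runs over partitions. We give $e_{j,\kappa}$ the weight $j^2+2|\kappa|$. Exterior multiplication by $e_k$ then maps $\Lambda_j$ to $\Lambda_{j-1}$ and has weight $1-2k$. Let $s_\kappa\in\C[S]$ be the Schur function in which the $k$-th elementary symmetric function is set equal to $(-1)^kS_k$. The map $\D\otimes\C[S]\psi^{2m}\to\cM_{2m}$ becomes
\[
\ev_m\colon\D\otimes\Lambda_{-m}\to\cM_{2m},\qquad X\otimes e_{-m,\kappa}\mapsto X(s_\kappa\psi^{2m}),
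\]
and it lowers weights by $m^2$. Up to normalization, the operators of \cite{BBS} are the exterior multiplications by
\[
Q=\sum_{k\ge1}\p_ke_k,\qquad C=C_0-\frac12\sum_{k,l,s\ge1}\frac{\p_k\p_l}{s}\,e_{k-s}\wedge e_{l+s},\qquad C_0=\sum_{l\ge1}(2l-1)\,e_{1-l}\wedge e_l .
\]
Only finitely many terms act nontrivially on a given wedge. These operators preserve the weight, and $Q^2=0$, $QC=CQ$. The space of \emph{null vectors} is
\begin{equation}\label{null}
C^{m+1}(\D\otimes\Lambda_{m+2})+C^mQ(\D\otimes\Lambda_{m+1})\subset\D\otimes\Lambda_{-m}.
\end{equation}
For instance, $Ce_{2,\emptyset}$ and $CQe_{2,\emptyset}$ give the relations
\[
3u^2-2S_2+\tfrac12\p_1^2u=0,\qquad \p_2\psi^2+3\p_1(u\psi^2)+\tfrac12\p_1^3\psi^2=0 .
\]

We turn to the Mumford system \cite{Mumford}. Let $R$ be the polynomial ring in the coefficients of
\[
U=z^g+\sum_{k=1}^gU_kz^{g-k},\qquad V=\sum_{k=1}^gV_kz^{g-k},\qquad W=z^{g+1}+\sum_{k=1}^{g+1}W_kz^{g+1-k},
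\]
where $U_k,V_k,W_k$ have weights $2k,2k+1,2k$. Write $UW+V^2=\sum_jf_jz^j$ and put $K=\C[f_0,\dots,f_{2g}]$. The ring $R_f$ is obtained from $R$ by giving numerical values to the $f_j$, and $R_0$ denotes the graded ring with $f=z^{2g+1}$. The $3g+1$ elements $f_0,\dots,f_{2g},V_1,\dots,V_g$ vanish together only at the origin, so they form a regular sequence. Therefore
\begin{equation}\label{chR}
\ch R=\ch K\cdot\ch R_0,\qquad \ch R_0=\binom{2g+1}{g}_{q^2}\,\prod_{k=1}^g\frac1{1-q^{2k+1}} .
\end{equation}

The Mumford flows are the commuting $K$-linear derivations $\p_1,\dots,\p_g$ of $R$ for which $\cD_g(\la)=\sum_k\la^{g-k}\p_k$ acts by
\begin{equation}\label{mum}
\begin{aligned}
\cD_g(\la)U(z)&=2\,\frac{U(\la)V(z)-V(\la)U(z)}{\la-z},\\
\cD_g(\la)V(z)&=\frac{W(\la)U(z)-U(\la)W(z)}{\la-z}-U(\la)U(z),\\
\cD_g(\la)W(z)&=2\,\frac{V(\la)W(z)-W(\la)V(z)}{\la-z}+2U(\la)V(z).
\end{aligned}
\end{equation}
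We let $\p_k$ act on $R$ by zero for $k>g$. When $f$ has simple roots, $\operatorname{Spec}R_f$ is the complement of the theta divisor in the Jacobian of $y^2=f(x)$, and the $\p_k$ span the invariant vector fields.

By a \emph{form} we mean an element of $R\otimes\Lambda(dt_1,\dots,dt_g)$, and $d=\sum_kdt_k\wedge\p_k$. We identify $g$-forms with functions by dividing by $dt_1\wedge\dots\wedge dt_g$. Identities between forms may be checked on the dense open set where the roots $x_j$ of $U$ are distinct and $y_j=V(x_j)\ne0$. There $y_j^2=f(x_j)$, the $x_j$ are local coordinates on the level sets of $K$, and
\[
\cD_g(\la)x_j=-2y_j\prod_{i\ne j}\frac{\la-x_i}{x_j-x_i}.
\]
For $\phi\in R[x]$ let $\bar\phi=\sum_k\bar\phi_kx^{g-k}$ be its remainder modulo $U(x)$. Lagrange interpolation gives
\begin{equation}\label{theta}
\theta(\phi):=\sum_{k=1}^g\bar\phi_k\,dt_k=-\sum_{j=1}^g\frac{\phi(x_j)\,dx_j}{2y_j}.
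\end{equation}
In particular $\theta(\phi)$ is closed for $\phi\in K[x]$. We identify $e_k$ with $x^{g-k}$ for $k\le g$ and extend $\theta$ to exterior products. Then $\theta(e_k)=dt_k$ for $1\le k\le g$, and
\begin{equation}\label{schur}
\theta(e_{1-\kappa_1}\wedge\dots\wedge e_{g-\kappa_g})=s_\kappa(x_1,\dots,x_g).
\end{equation}

Finally, put $\Phi(\la,z)=\sum_{j=0}^g(\la z)^j\bigl(2f_{2j}+f_{2j+1}(\la+z)\bigr)$ and define
\begin{equation}\label{Omega}
\sum_{k,l=1}^g\Omega_{kl}\,\la^{g-k}z^{g-l}=\frac{U(\la)W(z)+W(\la)U(z)+2V(\la)V(z)-\Phi(\la,z)}{(\la-z)^2}.
\end{equation}
The numerator is symmetric and vanishes at $\la=z$, so the quotient is a polynomial. The element $\Omega_{kl}=\Omega_{lk}\in R$ has weight $2k+2l-2$, and $\Omega_{k1}=U_k$. For a smooth curve the $\Omega_{kl}$ are, up to sign and numbering, the Kleinian $\wp$-functions \cite{BEL}. We put $\eta_l=\sum_k\Omega_{kl}\,dt_k$.

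\section{Generators and relations}\label{proofs}
\subsection{Null vectors and free resolutions}
Write $[\,\cdot\,]_+$ for the polynomial part of a Laurent series at infinity, and put $\sigma=V(z)/U(z)$. Define $\beta_l\in R$ and $\rho_l\in K[x]$ by
\[
\sum_{l=1}^g\beta_lz^{g-l}=\Bigl[U\frac{d\sigma}{dz}\Bigr]_+,\qquad
\sum_{l=1}^g\rho_l(x)z^{g-l}=\Bigl[\frac{\Phi(x,z)}{(x-z)^2}\Bigr]_+ .
\]
For $f=z^{2g+1}$ we have $\rho_l=(2l-1)x^{g+l-1}=(2l-1)e_{1-l}$. The first lemma is a form of the classical formula for the Kleinian $\zeta$-functions \cite{BEL}.

\begin{Lem}\label{eta}
We have $\eta_l=d\beta_l-\theta(\rho_l)$. In particular $\eta_l$ is closed.
\end{Lem}
\begin{proof}
We compute in $R[\la]((z^{-1}))$ modulo $U(\la)$. By \eqref{mum},
\[
\cD_g(\la)U(z)\equiv-\frac{2V(\la)U(z)}{\la-z},\qquad \cD_g(\la)\sigma\equiv\frac{W(\la)+2V(\la)\sigma}{\la-z}.
\]
It follows that
\[
\cD_g(\la)\Bigl(U\frac{d\sigma}{dz}\Bigr)\equiv\frac{W(\la)U(z)+2V(\la)V(z)}{(\la-z)^2}\equiv\sum_{k,l}\Omega_{kl}\la^{g-k}z^{g-l}+\frac{\Phi(\la,z)}{(\la-z)^2}.
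\]
Take the coefficient of $z^{g-l}$, put $\la=x$ and apply $\theta$, which kills the multiples of $U(x)$.
\end{proof}

Let $Q_g,C_g\in\D\otimes\Lambda(\C[x])$ be obtained from $Q,C$ by deleting all terms that contain an $e_k$ with $k>g$.

\begin{Lem}\label{finite}
The map $\D\otimes\Lambda^g\C[x]\to R_0$, $X\otimes\xi\mapsto X\theta(\xi)$, vanishes on the ideal generated by $Q_g$ and $C_g$.
\end{Lem}
\begin{proof}
In this proof $\xi$ denotes a product of forms $\theta(\phi)$ with $\phi\in\C[x]$. If it has $g-1$ factors, then $\sum_k\p_k(dt_k\wedge\xi)=d\xi=0$. This is the assertion for $Q_g$.

Put $p_s=\sum_jx_j^s$. By \eqref{theta}, multiplying $\theta(\phi_1)\wedge\dots\wedge\theta(\phi_g)$ by $p_s$ gives the sum of the $g$ products in which one $\phi_i$ is replaced by $x^s\phi_i$. Together with the assertion for $Q_g$, this shows that for $\xi$ with $g-1$ factors
\begin{equation}\label{first}
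dp_s\wedge\xi=\sum_k\p_k(p_s\,dt_k\wedge\xi)=\sum_{k=1}^g\p_k\bigl(\theta(e_{k-s})\wedge\xi\bigr).
\end{equation}

Let $\iota_l$ be the contraction with $\p_l$, and put
\[
\gamma_l=\sum_{s=1}^{g-l}\frac1s\,dp_s\wedge dt_{l+s},\qquad\beta=\sum_l\beta_l\,dt_l .
\]
We have $\log(z^{-g}U)=-\sum_sp_sz^{-s}/s$, and $\cD_g(\la)\log U(z)$ equals $-2U\,d\sigma/dz$ at $\la=z$. Hence $\sum_l\iota_l\gamma_l=2\beta$. Next, for $\phi\in\C[x]$,
\[
\sum_l\bigl(\iota_l\theta(\phi)\bigr)\gamma_l=\sum_{s}\frac1s\,dp_s\wedge\theta\bigl([x^{-s}\bar\phi]_+\bigr)
=-\sum_{i\ne j}\frac{\phi(x_i)-\phi(x_j)}{x_i-x_j}\,\frac{dx_j\wedge dx_i}{2y_i}.
\]
Each summand on the right is a $2$-form in two variables, so it is closed. Now let $\xi$ have $g-2$ factors. We have just seen that $\sum_l\gamma_l\wedge\iota_l\xi$ is closed. Since $\p_l=d\,\iota_l$ on $g$-forms,
\[
\sum_l\p_l(\gamma_l\wedge\xi)=2\,d\beta\wedge\xi .
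\]
By \eqref{first}, the left side is $\sum_{k,l,s}s^{-1}\p_k\p_l\bigl(\theta(e_{k-s}\wedge e_{l+s})\wedge\xi\bigr)$, summed over $k\le g$ and $l+s\le g$. By Lemma \ref{eta} and the symmetry of $\Omega_{kl}$, we have $d\beta=\sum_l\theta(\rho_l)\wedge dt_l$. Setting $f=z^{2g+1}$ gives the assertion for $C_g$.
\end{proof}

\begin{Lem}\label{pi}
There is a $\D$-linear ring homomorphism $\pi\colon\bigoplus_m\cM_{2m}\to R_0$ with $\pi S(z)=z^{-g}U(z)$ and $\pi(\psi^2)=U_g$. It maps $\cA$ onto $R_0$. For $g\ge2$ it is injective on each $\cM_{2m}$ in weights less than $2g$.
\end{Lem}
\begin{proof}
In $R_0$ we have $W_1=-U_1$, and \eqref{mum} gives
\[
\p_1U=2V,\qquad\p_1V=(z-2U_1)U-W,\qquad\p_1W=-2(z-2U_1)V .
\]
Define $\pi$ by $u^{(k)}\mapsto\p_1^kU_1$ and $(\psi^2,\psi\psi',\psi'^2)\mapsto(U(0),V(0),-W(0))$. This is consistent because $f(0)=0$, and it commutes with $\p_1$. The series $z^{-g}U$ solves \eqref{res}, so it equals $\pi S$. Hence $\pi(\cA)=R_0$. Comparing \eqref{flows} with the first line of \eqref{mum}, we get $\pi\p_k=\p_k\pi$ on $u$ and on $\psi^2$. These two elements generate the source as a differential ring, so $\pi$ is $\D$-linear.

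For the injectivity, take $\tilde V=\sum_{k=0}^{g-1}\tilde V_kz^{g-1-k}$ with $\tilde V_k$ of weight $2k+1$, and a monic $\tilde W$ of degree $g-1$. Let $B$ be the ring generated by the coefficients of $U,\tilde V,\tilde W$, subject to the $2g-1$ relations $U\tilde W+\tilde V^2=z^{2g-1}$. These relations and the $g$ elements $U_g,\tilde V_0,\dots,\tilde V_{g-2}$ vanish together only at the origin of $\C^{3g-1}$. So they form a regular sequence, and $U_g$ is not a zero divisor in $B$. The substitution
\[
V=\tilde V_0U-z\tilde V,\qquad W=z^2\tilde W+2\tilde V_0z\tilde V-\tilde V_0^2U
\]
defines a homomorphism $R_0\to B$. Extend the composite $\cA\to B$ to $\tilde\pi\colon\cA[v]\to B$ by $v\mapsto\tilde V_0$. For $\phi\psi^{2m}\in\cM_{2m}$ with $\phi\in\cA[v]$, the image of $\pi(\phi\psi^{2m})$ in $B$ is $\tilde\pi(\phi)U_g^m$.

The first $g-1$ relations of $B$ eliminate $\tilde W$, and the others have weight at least $2g$. So in weights less than $2g$ the ring $B$ is free on the $U_k$ and $\tilde V_k$. For $k<g$ we have $\tilde\pi S_k=U_k$ and $\tilde\pi S_k'=2(\tilde V_0U_k-\tilde V_k)$. Therefore $\tilde\pi$ is injective in these weights, and the claim follows.
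\end{proof}

\begin{Prop}\label{nullprop}
The map $\ev_m$ vanishes on the null vectors \eqref{null}.
\end{Prop}
\begin{proof}
Let $\xi$ be a basis element of $\Lambda_{m+2}$ or $\Lambda_{m+1}$. Choose an even $g$ so large that $2g$ exceeds the weight of $\xi$ and $\xi=\xi'\wedge T$, where $T=e_{g-m+1}\wedge e_{g-m+2}\wedge\cdots$. Then $U_g=x_1\cdots x_g$. So \eqref{schur} gives $\pi\ev_m(\zeta\wedge T)=\theta(\zeta)$ for every product $\zeta$ of $g$ symbols $e_k$ with $k\le g-m$.

Write $C_g=C'+C''$ and $Q_g=Q'+Q''$, where $C''$ and $Q''$ collect the terms in the ideal $I=(e_{g-m+1},\dots,e_g)$. The null vector in question is $(C'^{\,m+1}\xi')\wedge T$ or $(C'^{\,m}Q'\xi')\wedge T$. Modulo $C_g$ and $Q_g$, both $C'^{\,m+1}$ and $C'^{\,m}Q'$ lie in $I^{m+1}=0$. By Lemma \ref{finite}, $\pi\ev_m$ kills the null vector. By Lemma \ref{pi}, so does $\ev_m$.
\end{proof}

The next lemma is essentially the character count of \cite{BBS,NS}. It holds, with the same proof, in a \emph{finite version}. There $\D$ is replaced by $\D_g$ and $\Lambda_j$ by $\Lambda^{g-j}H$, while $Q=\sum_k\p_kdt_k$ and $C=C_0=\omega$. The roles of $e_l$ and $e_{1-l}$ are played by $dt_l$ and $-\eta_l/(2l-1)$, and weights are normalized so that $dt_1\wedge\dots\wedge dt_g$ has weight $0$.

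\begin{Lem}\label{resol}
For $j\ge0$ put $\cP_j=(\D\otimes\Lambda_j)/C(\D\otimes\Lambda_{j+2})$ and $\cN_j=\cP_j/Q\cP_{j+1}$.
\begin{enumerate}
\item The map $C^j\colon\D\otimes\Lambda_j\to\D\otimes\Lambda_{-j}$ is bijective. The module $\cP_j$ is free, and its space of generators has character $\ch\Lambda_j-\ch\Lambda_{j+2}$.
\item The complex $\cdots\to\cP_{m+1}\to\cP_m$ with differential $Q$ is a minimal free resolution of $\cN_m$. In particular $\ch\cN_m=\ch\D\cdot(\ch\Lambda_m-\ch\Lambda_{m+1})$.
\end{enumerate}
\end{Lem}
\begin{proof}
On the exterior algebra of $e_{1-l}$ and $e_l$, the operator $(2l-1)e_{1-l}\wedge e_l$ is the raising operator of an $\mathfrak{sl}_2$-action in which $e_l$ and $e_{1-l}$ are invariant. The space $\bigoplus_j\Lambda_j$ is the tensor product of these algebras, with almost all factors equal to $e_l$. So $C_0$ is the raising operator of an $\mathfrak{sl}_2$-action on it. This action preserves the finite-dimensional weight spaces, and its Cartan element acts by $-j$ on $\Lambda_j$. Hence $C_0^j\colon\Lambda_j\to\Lambda_{-j}$ is bijective, and $C_0$ is injective on $\Lambda_j$ for $j\ge1$. Since $C\equiv C_0$ modulo the $\p_k$, the graded Nakayama lemma shows that $C^j$ is bijective and that $C$ is split injective on $\D\otimes\Lambda_j$ for $j\ge1$. This proves (1).

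The complex $(\D\otimes\Lambda_\bullet,Q)$ is the tensor product of the Koszul complex of $\p_1,\p_2,\dots$ with $\Lambda(e_0,e_{-1},\dots)$. Its homology is spanned by the wedges containing every $e_k$ with $k\ge1$, so it is exact for $j\ge1$. Let $j\ge1$ and $a\in\D\otimes\Lambda_j$, and suppose that $Qa=Cb$. Then $CQb=0$, so $Qb=0$ and $b=Qc$ for some $c$. Now $Q(a-Cc)=0$, so $a-Cc$ lies in the image of $Q$. Thus $\cP_\bullet$ is exact for $j\ge1$. The resolution is minimal because $Q$ vanishes modulo the $\p_k$.
\end{proof}

\subsection{Proof of the main theorem}
We introduce new coordinates by
\[
\sum_{k\ge1}h_kz^{-k}=\log S(z),\qquad r(z)=\sum_{k\ge0}r_kz^{-k}=v-\frac{S'(z)}{2S(z)} .
\]
Thus $h_1=u$, $r_0=v$ and $r_k=-h_k'/2$ for $k\ge1$. The monomials
\begin{equation}\label{mon}
X=h_{\kappa_1}\cdots h_{\kappa_t}\,r_{\nu_1}\cdots r_{\nu_d}\,\psi^\alpha
\end{equation}
form a basis of $\cF_\alpha$. For $\alpha=n$, those with at most $n$ factors $r_0$ form a basis of $\cM_n$. We call $d$ the \emph{degree} of $X$. Let $M$ be either $\cF_\alpha$ or $\cM_n$, and let $M^{(d)}$ be its part of degree $d$. Then $M^{(0)}=\C[S]\psi^\alpha$.

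The identities \eqref{flows} become
\begin{equation}\label{Dh}
\cD(\la)\log S(z)=2S(\la)\,\frac{r(\la)-r(z)}{\la-z},\qquad\cD(\la)\log\psi=S(\la)\,\frac{r(\la)}\la .
\end{equation}
Put $\Gamma(z)=z(S(z)^{-2}-1)$. We have $S'=2(v-r)S$, and \eqref{res} together with $v'=-2u-v^2$ gives $r'=r^2-2vr+\Gamma$. Since $r(z)=\p_x\bigl(\log\psi-\frac12\log S(z)\bigr)$, differentiating \eqref{Dh} in $x$ yields
\begin{equation}\label{Dr}
\cD(\la)r(z)=S(\la)\left(\frac{(r(\la)-r(z))^2-\Gamma(\la)+\Gamma(z)}{\la-z}-\frac{r(\la)^2-\Gamma(\la)}{\la}\right).
\end{equation}
Hence $\cD(\la)=\cD^+(\la)+\cD^-(\la)$, where $\cD^\pm(\la)=\sum_k\la^{-k}\p_k^\pm$ changes the degree by $\pm1$. The part $\cD^-$ consists of the terms with $\Gamma$. Both parts preserve $M$, because $M$ is graded by degree. Define operators $\cE_i$ on $M$ by
\[
\sum_{i\ge0}\la^{-i-1}\cE_i\phi=\cD^+(\la)\bigl(S(z)^{-1}\phi\bigr)\Big|_{z=\la}.
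\]
By construction, the image of each $\cE_i$ lies in $\sum_k\p_k^+M$.

For monomials \eqref{mon} we write $Y\prec X$ in two cases: if $Y$ has fewer factors $h$ than $X$, or if it has equally many and a smaller value of $\sum_j\nu_j^2$. The next two lemmas are our counterparts of the two arguments of \cite{LWZ}.

\begin{Lem}\label{diag}
Let $X$ be a monomial of positive degree. Let $i$ be the smallest index such that $r_i$ divides $X$, and let $a$ be the exponent of $r_i$ in $X$. Then
\[
\cE_i(X/r_i)=(2i+\alpha+1-a)\,X+(\text{monomials}\prec X).
\]
\end{Lem}
\begin{proof}
Define derivations $E_i$ by $S(\la)^{-1}\cD^+(\la)=\sum_{i\ge0}\la^{-i-1}E_i$. By \eqref{Dh}, the value of $\cD^+(\la)S(z)^{-1}$ at $z=\la$ is $-2\,dr/d\la$. So $\cE_i=E_i+2i\,r_i$. Insert the expansion
\[
\frac{r(\la)-r(z)}{\la-z}=-\sum_{i\ge0,\ k\ge1}r_{i+k}\,\la^{-i-1}z^{-k}
\]
into \eqref{Dh} and \eqref{Dr}. This gives
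\[
E_i\psi^\alpha=\alpha\,r_i\psi^\alpha,\qquad E_ih_k=-2r_{i+k},\qquad
E_ir_c=\sum_{b=0}^{c-1}r_br_{i+c-b}-\sum_{b=0}^{i}r_br_{i+c-b}.
\]
Apply $\cE_i$ to $X/r_i$ by the Leibniz rule. The term $2i\,r_i$ and the factor $\psi^\alpha$ contribute $(2i+\alpha)X$. Since $E_ir_i=-r_i^2$, the $a-1$ factors $r_i$ contribute $-(a-1)X$. A factor $h_k$ contributes a monomial with fewer factors $h$. A factor $r_c$ with $c>i$ contributes the monomials obtained from $X$ by replacing $r_ir_c$ with $r_br_{i+c-b}$, $i<b<c$. These have a smaller sum of squares.
\end{proof}

Let $\ell\ne0$ be a linear functional on $M$ supported in a single weight. Its \emph{order} is the largest $N$ with $\ell(u^NM)\ne0$. This is finite because $u$ has positive weight. If $\ell$ is written as the residue against a polar part in the variables $h_k,r_k$, then $N+1$ is the order of the pole at $u=0$.

\begin{Lem}\label{pole}
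If $\ell$ has order $N$ and $\ell\circ\cD^+(\la)=0$, then $\ell(u^Nr_kM)=0$ for all $k\ge1$.
\end{Lem}
\begin{proof}
We have $\cD^+(\la)u=S'(\la)$. So for $\phi\in M$,
\[
0=\ell\bigl(\cD^+(\la)(u^{N+1}\phi)\bigr)=(N+1)\,\ell\bigl(u^NS'(\la)\phi\bigr)+\ell\bigl(u^{N+1}\cD^+(\la)\phi\bigr).
\]
The last term vanishes by the definition of $N$. It remains to note that the $S_k'$ and the $r_k$, $k\ge1$, generate the same ideal of $\cA$.
\end{proof}

\begin{Prop}\label{gen}
Let $M=\cF_\alpha$ with $\alpha\notin\Z$, or $M=\cM_n$ with $\alpha=n\ge0$. Then
\[
M=\C[S]\psi^\alpha+\sum_k\p_kM .
\]
\end{Prop}
\begin{proof}
We first show that $M^{(d)}=\sum_k\p_k^+M^{(d-1)}$ for $d\ge1$. Otherwise there is a functional $\ell\ne0$, supported in degree $d$ and in a single weight, with $\ell\circ\cD^+(\la)=0$.

Suppose that $\alpha\notin\Z$ or $d\le n$. Among the finitely many monomials with $\ell(X)\ne0$ choose one that is minimal for $\prec$. Since $\ell\circ\cE_i=0$, Lemma \ref{diag} gives $2i+\alpha+1-a=0$. This is impossible for $\alpha\notin\Z$. It is also impossible for $\alpha=n$, since $a\le d\le n$.

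Suppose now that $M=\cM_n$ and $d>n$. A monomial of $\cM_n$ has at most $n$ factors $r_0$, so $M^{(d)}\subset\sum_{k\ge1}r_kM$. Let $N$ be the order of $\ell$. Lemma \ref{pole} gives $\ell(u^NM^{(d)})=0$. As $u$ has degree $0$, this means that $\ell(u^NM)=0$, contrary to the definition of $N$.

Therefore $M^{(d)}\subset\sum_k\p_kM+M^{(d-2)}$ for all $d\ge1$, and induction on $d$ finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of the Main Theorem}]
By Proposition \ref{gen} and induction on the weight, $M=\D\cdot\C[S]\psi^\alpha$. By \eqref{chM}, the spaces $\D\otimes\C[S]$ and $\cF_\alpha$ have the same character. This proves (1).

By Proposition \ref{nullprop}, the map $\ev_m\circ\,C^m$ induces a map $\cN_m\to\cM_{2m}$ that lowers weights by $m^2$. It is surjective by (1) and Lemma \ref{resol}(1). By Lemma \ref{resol}(2) and \eqref{chM},
\[
\ch\cN_m=\frac{q^{m^2}-q^{(m+1)^2}}{\prod_{k\ge1}(1-q^k)}=q^{m^2}\ch\cM_{2m}.
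\]
So the map is bijective, and the kernel of $\ev_m$ is exactly \eqref{null}. Lemma \ref{resol} now identifies $\cM_{2m}$ with the $m$-th syzygy module of $\cN_0\cong\cA$, and it gives \eqref{tor}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{NS}}]
We use the finite version of Lemma \ref{resol}, in which $\cP_j=\D_g\otimes P^{g-j}$. The products of $g$ forms chosen among the $dt_k$ and $\eta_l$ are, up to sign, the minors of $(\Omega_{kl})$. The forms $\eta_l$ are closed by Lemma \ref{eta}, and $\omega$ maps to zero because $\Omega_{kl}$ is symmetric. We thus obtain a weight-preserving homomorphism of $K\otimes\D_g$-modules
\begin{equation}\label{iso}
K\otimes\cN_0\to R .
\end{equation}

By \eqref{conj}, Lemma \ref{pi} and \eqref{schur}, the space $R_0/\sum_k\p_kR_0$ is spanned by products of $g$ closed forms $\theta(x^a)$. We examine these forms over $R_0$. For $a<g$ they are the $dt_k$. For $g\le a<2g$ they are multiples of the $\eta_l$ modulo exact forms, by Lemma \ref{eta}. For $a=2g+b$ with $b\ge0$ they are exact, because the identity
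\[
d\sum_jy_jx_j^b=-\theta\Bigl(x^b\frac{df}{dx}+2b\,x^{b-1}f\Bigr)
\]
holds over $R$ and its right side reduces to $-(2g+1+2b)\,\theta(x^{2g+b})$. So the minors span $R_0/\sum_k\p_kR_0$. By the graded Nakayama lemma, \eqref{iso} is surjective.

Since $\ch\Lambda^{g-j}H=q^{j^2}\binom{2g}{g-j}_{q^2}$, Lemma \ref{resol} and \eqref{chR} give
\[
\frac{\ch\cN_0}{\ch\D_g}=\binom{2g}{g}_{q^2}-q\binom{2g}{g-1}_{q^2}
=\binom{2g}{g}_{q^2}\frac{(1-q)(1+q^{2g+1})}{1-q^{2g+2}}=\frac{\ch R_0}{\ch\D_g}.
\]
Hence \eqref{iso} is bijective. Specializing $K$ at $f$, we get $R_f\cong\cN_0$, which proves (1).

The complex in (2) is the Koszul complex of $R_f$. Its $k$-th cohomology is therefore $\Tor^{\D_g}_{g-k}(R_f,\C)$, which has the dimension of $P^k$ by (1). For $k=g$ the natural map is surjective, hence bijective. We proceed by descending induction on $k$. If $\xi\in P^k$ maps to an exact form, then so does every $dt_l\wedge\xi$. These elements then vanish in $P^{k+1}$, that is, $Q(1\otimes\xi)=0$. By exactness $1\otimes\xi$ lies in the image of $Q$, which vanishes modulo the $\p_l$. So $\xi=0$, and (2) follows.

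Finally, $\p_k\p_l\log\tau$ is the unique homogeneous element of $\cA$ whose $x$-derivative is $\p_kS_l$. Since $\eta_l$ is closed, $\p_1\Omega_{kl}=\p_kU_l$. By Lemma \ref{pi}, the map $\pi\colon\cA\to R_0$ is bijective in weights less than $2g$, so it sends $\p_k\p_l\log\tau$ to $\Omega_{kl}$ for $k+l\le g$. The last assertion now follows from (1) by letting $g$ grow.
\end{proof}

\section{Conclusion}\label{conc}
The conjectures of \cite{BBS,NS} arose from quantum theory, where the flows become commutators with the local integrals of motion. Formula \eqref{tor} shows that $\Tor_j$ lives only in weights congruent to $j$ modulo $2$. This parity makes the classical answer stable under quantization.

\begin{Th}\label{quantum}
Let $M$ be a graded module over $\D\otimes\C[[\hbar]]$ whose weight spaces are free of finite rank over $\C[[\hbar]]$, and suppose that $M/\hbar M\cong\cM_{2m}$. Then $\Tor_j^{\D}(M,\C)$ is free over $\C[[\hbar]]$, with graded rank given by \eqref{tor}. In particular, every element of odd weight lies in $\sum_k\p_kM$.
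\end{Th}
\begin{proof}
In each weight, the Koszul complex of $M$ is a finite complex of free $\C[[\hbar]]$-modules of finite rank. It is thus a direct sum of copies of $\C[[\hbar]]$ and of two-term complexes with differential $\hbar^a$, $a\ge0$. A summand with $a\ge1$ would contribute to two consecutive groups $\Tor_j^{\D}(\cM_{2m},\C)$ in the same weight. This is excluded by \eqref{tor}.
\end{proof}

Feigin and Frenkel \cite{FF} proved that the KdV Hamiltonians quantize to commuting zero modes of fields in the Virasoro vertex algebra. With $\hbar=1/c$ and the generators rescaled by $\hbar$, this makes the vacuum module a deformation of $\cA$ of the above kind. So for generic central charge $c$, the quotient of the vacuum module by the action of the local integrals of motion has the character
\[
\frac{1-q^4}{\prod_{k\ge1}(1-q^{2k})} .
\]

Three questions are left open. We have not found the exceptional values of $c$. For odd $n$ we have given generators of $\cM_n$ but not the relations. Finally, our co-ordinates use the fact that the $S_k$ and $S_k'$ generate $\cA$, and the Drinfeld--Sokolov hierarchies of higher rank will need a substitute for it.

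\end{document}
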